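\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Optimal norm estimates for random tensors with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a random tensor of order $d$ whose entries are independent and have mean $0$. We give a two-sided estimate, with constants depending only on $d$, for the expected injective norm of $X$ with respect to arbitrary unconditional norms. The estimate involves only the absolute values of the entries and one auxiliary random variable per index. For Gaussian entries, it extends Chevet's inequality on unconditional sets to every variance profile. For the Euclidean norm in total dimension $n$, we deduce that the expected norm exceeds the expected length of the longest fiber by a factor of at most
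\[O_d\big((\log n)^{(d-1)/(2d)}\big).\]
This is optimal for every $d$ and extends a theorem of Seginer for matrices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Fix $d\ge 2$ and disjoint nonempty finite sets $V_1,\dots,V_d$, called modes. Let $V$ be their union and let $n=|V|$. A tensor of order $d$ is a real array $A=(a_\alpha)$ indexed by $\alpha\in V_1\times\dots\times V_d$. We also view $\alpha$ as a $d$-element subset of $V$. Let $\K\subseteq\R^V$ be nonempty, compact, and \emph{unconditional}, that is, invariant under changing the signs of coordinates. Define
\[\norm{A}_{\K}:=\sup_{x\in\K}A(x),\qquad A(x):=\sum_\alpha a_\alpha x^\alpha,\qquad x^\alpha:=\prod_{v\in\alpha}x_v.\]
When $\K$ is a product of unit balls, one for each mode, this is the injective norm. For Euclidean balls we write $\norm{A}$, which is the operator norm if $d=2$.

A \emph{fiber} of $A$ is a vector obtained by fixing all indices but one. Let $\sigma(A)$ be the largest Euclidean norm of a fiber, so that $\sigma(A)\le\norm{A}$. For two important classes of random tensors this bound can be reversed. For matrices, the results are due to Seginer \cite{Seg} and to Lata{\l}a, van Handel, and Youssef \cite{LHY}. Following work of Boedihardjo \cite{Boe}, Lucca and Pesenti \cite{LP}, and Zhou and Zhu \cite{ZZ}, they were recently extended to all orders by Lin and Lu and by Dai and Wang.

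\begin{theorem}[\cite{LL,DW}]\label{thm:known}
Suppose that the entries of $X$ have mean $0$ and are either i.i.d.\ or independent and Gaussian. Then $\E\norm{X}\asymp_d\E\sigma(X)$.
\end{theorem}

This raises three questions. What replaces Theorem~\ref{thm:known} for general independent entries? What happens for other norms? And by how much can the comparison with fibers fail?

\subsection{Arbitrary entries and arbitrary unconditional norms}
Theorem~\ref{thm:known} is false for general independent entries \cite{Seg,LL}, and the bound obtained by comparison with Gaussians can be too large by a factor of $\sqrt{\log n}$ \cite{DW}. For matrices with entries $\pm a_{ij}$, Lata{\l}a and \'Swi\k{a}tkowski \cite{LSw} conjectured a two-sided estimate, which Lata{\l}a \cite{Lat} proved up to a factor of $\log\log\log n$; see also \cite{Mel}. To our knowledge, the literature contains no two-sided estimate covering all independent entries when $d\ge3$, even for the Euclidean norm. Our main result gives one for every $d$ and every $\K$.

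For a vector $z$ and $y\ge0$, let
\[N(z,y):=\max\{\langle h,z\rangle:\norm{h}_\infty\le1,\ \norm{h}_2^2\le y\}.\]
For $y\ge 1$ this is, up to an absolute constant, the sum of the $\lfloor y\rfloor$ largest $|z_i|$ plus $\sqrt y$ times the Euclidean norm of the remaining coordinates (see \cite{MS}). Throughout, $(\eta_v)_{v\in V}$ are i.i.d., independent of everything else, with $\PP[\eta_v\ge t]=e^{1-t}$ for $t\ge1$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $X$ be a random tensor of order $d$ with independent entries of mean $0$, let $\K$ be unconditional, and let
\[M:=\E\sup_{x\in\K}\sum_{v\in V}N\big((X_\alpha x^\alpha)_{\alpha\ni v},\,\eta_v\big).\]
Then
\[(Cd)^{-1}M\le\E\norm{X}_{\K}\le Cd\,M.\]
\end{theorem}

Like $\E\sigma(X)$, the quantity $M$ is monotone in the $|X_\alpha|$, so no cancellation is left in it. It is still an expected supremum, and evaluating it for a particular $\K$ is a separate task, which we carry out below in three cases. For Rademacher and Gaussian tensors, the proof also gives an equivalent deterministic quantity; see \eqref{eq:Gamma}.

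\begin{remark}
The set $\K$ need not be convex or a product. For instance, the theorem covers the largest norm of a sub-tensor of a given size.
\end{remark}

\subsection{Chevet's inequality with a variance profile}
Let $A\circ g=(a_\alpha g_\alpha)$, where the $g_\alpha$ are independent standard Gaussians. If $A$ is the all-ones matrix, Chevet's inequality \cite{Che} determines the expected norm of $A\circ g$ between any two normed spaces. For a general matrix $A$, even the $\ell_p\to\ell_q$ norms were the subject of conjectures \cite{GHLP,APSS}. These were proved, with constants depending on $p$ and $q$, by Lata{\l}a and Strzelecka \cite{LSt} for $p\le2\le q$ and by Pellegrino and Teixeira \cite{PT} in the remaining cases. The next result applies to all unconditional norms and all orders, and its constants do not depend on the norm.

\begin{theorem}\label{thm:gauss}
For every tensor $A$ of order $d$ and every unconditional $\K$,
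\[\E\norm{A\circ g}_{\K}\asymp_d\E\sup_{x\in\K}\sum_{v\in V}|g_v|\Big(\sum_{\alpha\ni v}(a_\alpha x^\alpha)^2\Big)^{1/2},\]
where the $g_v$ are independent standard Gaussians. If $\K$ is the product of the unit balls of $\ell_{p_1},\dots,\ell_{p_d}$, where $p_\ell\in[1,2]$ has conjugate exponent $q_\ell$, then
\[\E\norm{A\circ g}_{\K}\asymp_d\max_{\ell}\ \E\max_{f}\norm{(a_\alpha g_\alpha)_{\alpha\in f}}_{q_\ell},\]
where $f$ runs over the fibers in direction $\ell$.
\end{theorem}

For the operator norm, the process in the first formula appears in work of van Handel \cite{vH}.

\begin{remark}
The $\ell_{q_\ell}$ norm of a fiber is a Lipschitz function of $g$, with constant equal to the largest $|a_\alpha|$ on the fiber. Parallel fibers are disjoint, so the $j$th largest of these constants is $O(\E\max_\alpha|a_\alpha g_\alpha|/\sqrt{\log(j+1)})$. Gaussian concentration and a union bound therefore turn the second formula into
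\[\E\norm{A\circ g}_{\K}\lesssim_d\max_\ell\sqrt{\min\{q_\ell,\log(e|V_\ell|)\}}\,\max_f\norm{(a_\alpha)_{\alpha\in f}}_{q_\ell}+\E\max_\alpha|a_\alpha g_\alpha|.\]
The case $d=2$ is \cite[Conjecture~5]{LSt}, for which Bednorz, Martynek, and Meller \cite{BMM} have proposed a proof by a different method.
\end{remark}

\subsection{Optimal comparison with fibers}
Seginer \cite{Seg} also showed that for matrices with independent centered entries, the ratio $\E\norm{X}/\E\sigma(X)$ is $O(\log^{1/4}n)$, and that this is sharp. For $d\ge3$, the results of \cite{DW} give the bound $O_d(\sqrt{\log n})$. We find the correct order for every $d$.

\begin{theorem}\label{thm:fiber}
If $X$ is a random tensor of order $d$ with independent entries of mean $0$, then
\[\E\sigma(X)\le\E\norm{X}\lesssim_d(\log n)^{(d-1)/(2d)}\,\E\sigma(X).\]
For every $d$ and all large $n$, the upper bound is attained up to a factor depending only on $d$.
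\end{theorem}

Let $A\circ\eps=(a_\alpha\eps_\alpha)$, where the $\eps_\alpha$ are independent uniform signs. For matrices, the conjecture of \cite{LSw} predicts in particular that
\begin{equation}\label{eq:weak}
\E\norm{A\circ\eps}\lesssim\sigma(A)+\sup_x\norm{(A\circ\eps)(x)}_{L_{\log n}},
\end{equation}
where $x$ runs over the product of the Euclidean balls. Our last result shows that this formula cannot replace Theorem~\ref{thm:main} for tensors.

\begin{theorem}\label{thm:latin}
Let $A$ be a partial Latin square, that is, a $\{0,1\}$-valued tensor of order $3$ with at most one $1$ in each fiber. Then
\[\E\norm{A\circ\eps}\lesssim(\log n\cdot\log\log n)^{1/4}.\]
For the addition table of $\mathbb{F}_2^r$ this order is attained, whereas the right side of \eqref{eq:weak} is $O(\log^{1/4}n)$.
\end{theorem}

\subsection{Organization}
The plan of the proof has a parallel in the work of Jain, Sah, and Sawhney \cite{JSS} on regularizing the norm of an i.i.d.\ matrix by zeroing out a sub-matrix. Refining the damping argument of Rebrova and Vershynin \cite{RV}, they give each column a weight, so that the weighted sums of squares are surely bounded while the price of the weights is bounded in expectation. They select columns by thresholding these weights \cite[Section~2]{JSS}. They then prove a self-normalized inequality which holds for all large sets of columns at once \cite[Proposition~3.1]{JSS}, so that the selection may be adaptive.

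We carry out two analogous steps for each test vector $x$ and at every scale. Both steps need new proofs, since the entries are no longer identically distributed. Section~\ref{sec:restrictions} contains the inequality for restrictions, and Section~\ref{sec:weights} constructs the weights. Section~\ref{sec:large} treats large entries in the Euclidean case. The theorems are deduced in Section~\ref{sec:proofs}.

\subsection{Notation}
For $S\subseteq V$, the tensor $A_S$ is obtained from $A$ by zeroing out all entries with $\alpha\not\subseteq S$, and $\eta(S)=\sum_{v\in S}\eta_v$. The constants implicit in $\lesssim$ and $\asymp$ are absolute, except that they may depend on $d$ when it appears as a subscript.

\section{Controlling restrictions}\label{sec:restrictions}
A \emph{scheme} assigns to each $x\in\K$ sets $\emptyset=S_0(x)\subseteq S_1(x)\subseteq\cdots$, eventually equal to $V$, such that $|S_j(x)|\le2^j$ and the map $x\mapsto S_j(x)$ takes at most $2^{2^j}$ values. For a random tensor $X$, let
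\begin{equation}\label{eq:Gamma}
\Gamma(X):=\inf_{\text{schemes}}\ \sup_{x\in\K}\ \sum_{j\ge1}\big\lVert X_{S_j(x)}(x)-X_{S_{j-1}(x)}(x)\big\rVert_{L_{2^j}}.
\end{equation}
In contrast with ordinary chaining, only the supports are counted here. The values of the coordinates of $x$ are never discretized.

\begin{proposition}\label{prop:restrictions}
Let $X$ be a random tensor of order $d$ with finite moments of all orders. Then $\E\norm{X}_{\K}\lesssim d\,\Gamma(X)$.
\end{proposition}

No independence is required. The proof rests on the following self-normalized inequality. Counting the dimension of a space of powers is a known device; see Barvinok \cite{Bar}, Lata{\l}a and Nayar \cite{LN}, and, for injective norms, Dartois and McKenna \cite{DM}.

\begin{lemma}\label{lem:self}
Let $k\ge2$ be even and let $S\subseteq V$ have size at most $k$. Let $Y=Y_S$ be a random tensor of order $d$ with finite moments of all orders. There is a random variable $R\ge0$ with $\E R^k\le(ed)^k$ such that, almost surely,
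\[|Y(x)|\le R\,\norm{Y(x)}_{L_k}\quad\text{for all }x\in\R^V.\]
\end{lemma}
\begin{proof}
The function $Y(x)^{k/2}$ is a polynomial of degree at most $dk/2$ in at most $k$ variables. Its random coefficients span a subspace of $L_2(\PP)$ of dimension
\[D\le\binom{k+dk/2}{k}\le(e(1+d/2))^k\le(ed)^k.\]
Let $\phi_1,\dots,\phi_D$ be an orthonormal basis of this subspace, and expand each coefficient in it. Almost surely, for all $x$, we get $Y(x)^{k/2}=\sum_ic_i(x)\phi_i$, where the $c_i(x)$ are deterministic and $\sum_ic_i(x)^2=\E Y(x)^k$. By Cauchy--Schwarz, we may take $R^k=\sum_i\phi_i^2$, which has mean $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:restrictions}]
Fix a scheme. For $j\ge1$, the pair $(S_{j-1}(x),S_j(x))$ takes at most $4^{2^j}$ values $(S',S)$. Apply Lemma~\ref{lem:self} to each tensor $X_S-X_{S'}$ with $k=2^j$, and let $R_*$ be the supremum of all the resulting variables $R$, over all $j$. By Markov's inequality,
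\[\PP[R_*>t]\le\sum_{j\ge1}(4ed/t)^{2^j},\]
so $\E R_*\lesssim d$. Writing $X(x)$ as a telescoping sum shows that $|X(x)|$ is at most $R_*$ times the sum in \eqref{eq:Gamma}, simultaneously for all $x\in\K$.
\end{proof}

\section{Choosing the restrictions}\label{sec:weights}
Fix $A$ and $\K$. We treat two cases together: either $\xi=\eps$ and $B=1$, or $\xi=g$ and $B=\infty$. Let
\begin{align*}
N_B(z,y)&:=\max\{\langle h,z\rangle:\norm{h}_\infty\le B,\ \norm{h}_2^2\le y\},\\
\Phi(y)&:=\sup_{x\in\K}\sum_{v\in V}N_B\big((a_\alpha x^\alpha)_{\alpha\ni v},y_v\big)\qquad(y\in[0,\infty)^V).
\end{align*}
Thus $N_1=N$ and $N_\infty(z,y)=\sqrt y\norm{z}_2$. This section is devoted to the following statement.

\begin{proposition}\label{prop:equiv}
In both cases,
\[\Gamma(A\circ\xi)\lesssim\E\Phi(\eta)\lesssim d\,\E\norm{A\circ\xi}_{\K}.\]
\end{proposition}

Write $M=\E\Phi(\eta)$. We may assume that $M>0$, since otherwise every $a_\alpha x^\alpha$ vanishes on $\K$.

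\subsection{Weights}
For $t\in\R$ and $T>0$, let
\[\psi(t,T):=\sup_{0\le h\le B}(h|t|-Th^2).\]
This is nonnegative, and it is convex and nonincreasing in $T$. By Lagrange duality,
\begin{equation}\label{eq:dual}
N_B(z,y)=\inf_{T>0}\Big(Ty+\sum_\alpha\psi(z_\alpha,T)\Big)\qquad(y>0).
\end{equation}
We will also use that, for $k\ge1$ and $T>0$,
\begin{equation}\label{eq:moment}
\Big\lVert\sum_\alpha\xi_\alpha z_\alpha\Big\rVert_{L_k}\le kT+2\sum_\alpha\psi(z_\alpha,T).
\end{equation}
Indeed, in both cases the left side is at most $\sqrt k\norm{z}_2\le kT+\norm{z}_2^2/(4T)$. This suffices if $B=\infty$, since then $\psi(t,T)=t^2/(4T)$. If $B=1$, apply this bound after damping each $z_\alpha$ to absolute value $\min\{|z_\alpha|,T\}$, and bound the remainder by its $\ell_1$ norm. Both $\min\{|t|,T\}^2/(4T)$ and $(|t|-T)_+$ are at most $\psi(t,T)$, which gives \eqref{eq:moment}.

The next lemma is our counterpart of the damping lemma \cite[Lemma~2.2]{JSS}.

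\begin{lemma}\label{lem:weights}
There are vectors $T(x)\in(0,\infty)^V$, $x\in\K$, such that
\[\sup_{x\in\K}\sum_{v\in V}\sum_{\alpha\ni v}\psi(a_\alpha x^\alpha,T_v(x))\lesssim M\qquad\text{and}\qquad\E\sup_{x\in\K}\langle T(x),\eta\rangle\lesssim M.\]
\end{lemma}

We need two tools. The first passes from medians to means.

\begin{lemma}\label{lem:median}
Let $F:[0,\infty)^V\to[0,\infty)$ be nondecreasing in each coordinate, with $F(\lambda y)\le\lambda F(y)$ for $\lambda\ge1$. If $\PP[F(\eta)\le K]\ge1/2$, then $\E F(\eta)\le2K$.
\end{lemma}
\begin{proof}
Let $\lambda\ge1$ be an integer. The coordinatewise minimum $\eta'$ of $\lambda$ independent copies of $\eta$ has the law of $1+(\eta-1)/\lambda$, which is at least $\eta/\lambda$. Hence $\PP[F(\eta)>\lambda K]\le\PP[F(\eta')>K]\le2^{-\lambda}$. Now sum over $\lambda$.
\end{proof}

The second is the theorem of Park and Pham on selector processes. Here $\Omega_p$ is a random subset of $\Omega$ containing each element independently with probability $p$.

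\begin{theorem}[{\cite[Theorem~1.2]{PP}}]\label{thm:PP}
There is an absolute constant $L$ with the following property. Let $\Omega$ be finite, $p\in(0,1)$, $\mathcal{W}\subseteq[0,\infty)^\Omega$, and $F(S)=\sup_{w\in\mathcal{W}}\sum_{i\in S}w_i$. If $0<\E F(\Omega_p)<\infty$, there is a family $\mathcal{G}$ of subsets of $\Omega$ such that $\sum_{G\in\mathcal{G}}p^{|G|}\le1/2$ and every $S$ with $F(S)\ge L\,\E F(\Omega_p)$ contains a member of $\mathcal{G}$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
The function $\Phi$ is nondecreasing, satisfies $\Phi(\lambda y)\le\lambda\Phi(y)$ for $\lambda\ge1$, and has $\Phi(\mathbf{1})\le M$. Its sublevel sets need not be convex. We first find a compact convex set $\Xi\subseteq[1,\infty)^V$ with
\begin{equation}\label{eq:Xi}
\PP[\eta\in\Xi]\ge1/2\qquad\text{and}\qquad\sup_{y\in\Xi}\Phi(y)\le16(L+1)M.
\end{equation}

Let $R$ be a large integer, $\Omega=V\times\{1,\dots,R\}$, and $p=1/R$. For $S\subseteq\Omega$, let
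\[y_v(S)=\max\{\log(eR/c):(v,c)\in S\},\]
with the value $0$ if there is no such $c$. Then $F(S)=\Phi(y(S))$ has the form required in Theorem~\ref{thm:PP}: the supremum is over $x\in\K$ and over the choice of one element $(v,c_v)$ for each $v$. The variables $y_v(\Omega_p)$ are independent and satisfy $\PP[y_v(\Omega_p)\ge t]\le e^{1-t}$, so $0<\E F(\Omega_p)\le M$.

Let $\mathcal{G}$ be given by Theorem~\ref{thm:PP}. Discard those $G$ in which two elements share a first coordinate, and write $V(G)$ for the set of first coordinates of $G$. Define the convex function
\[\Theta(y):=\sum_{G\in\mathcal{G}}p^{|G|}\exp\Big(\sum_{v\in V(G)}(2y_v-1)\Big).\]
We claim that $\Theta(y)\ge1$ whenever $y\in[0,\log R]^V$ and $\Phi(y)\ge(L+1)M$. Let $U=\{v:y_v\ge1\}$, so that $\Phi(y\mathbf{1}_U)\ge\Phi(y)-\Phi(\mathbf{1})\ge LM$. Independently for $v\in U$, choose $c_v$ uniformly from the integers in $[1,Re^{1-y_v}]$. There are at least $Re^{-y_v}$ of these. The set $S=\{(v,c_v):v\in U\}$ satisfies $y(S)\ge y\mathbf{1}_U$, so it always contains a member of $\mathcal{G}$, and this member was not discarded. Therefore
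\[1\le\sum_{G\in\mathcal{G}}\PP[G\subseteq S]\le\sum_{G:\,V(G)\subseteq U}p^{|G|}\exp\Big(\sum_{v\in V(G)}y_v\Big)\le\Theta(y),\]
which proves the claim.

Now let
\[\Xi:=\{y\in[1,16\log R]^V:\Theta(y/16)\le3/4\}.\]
The claim gives the second part of \eqref{eq:Xi}. Since $\E e^{\eta_v/8-1}=\frac87e^{-7/8}<1/2$ and $\emptyset\notin\mathcal{G}$, we have $\E\Theta(\eta/16)\le1/4$. Thus $\PP[\eta\in\Xi]\ge2/3-enR^{-16}$, which gives the first part for large $R$.

Finally, fix $x\in\K$. By Sion's minimax theorem and \eqref{eq:dual},
\[\inf_{T\in(0,\infty)^V}\max_{y\in\Xi}\Big(\langle T,y\rangle+\sum_v\sum_{\alpha\ni v}\psi(a_\alpha x^\alpha,T_v)\Big)=\max_{y\in\Xi}\sum_vN_B\big((a_\alpha x^\alpha)_{\alpha\ni v},y_v\big)\le16(L+1)M.\]
Choose $T(x)$ for which the maximum on the left is at most $17(L+1)M$. The first assertion follows at once. The second follows from Lemma~\ref{lem:median}, applied to $y\mapsto\sup_x\langle T(x),y\rangle$.
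\end{proof}

\subsection{From weights to restrictions}
The weights are nonnegative and $\eta_v-1$ is distributed as the absolute value of a symmetric exponential variable. We can therefore apply the following part of Talagrand's theorem on exponential processes.

\begin{theorem}[\cite{Tal}]\label{thm:Tal}
Let $\mathcal{T}\subseteq\R^V$ be bounded, and let $\zeta$ have independent coordinates with density $e^{-|t|}/2$. There are sets $\mathcal{T}_j\subseteq\R^V$ with $|\mathcal{T}_j|\le2^{2^j}$ such that
\[\sup_{T\in\mathcal{T}}\sum_{j\ge0}2^j\min_{T'\in\mathcal{T}_j}\norm{T-T'}_\infty\lesssim\E\sup_{T\in\mathcal{T}}\langle T,\zeta\rangle.\]
\end{theorem}

\begin{proof}[Proof of the first inequality in Proposition~\ref{prop:equiv}]
Apply Theorem~\ref{thm:Tal} to the set of weights from Lemma~\ref{lem:weights}. Note that $\norm{T(x)}_1\lesssim M$, since $\eta\ge\mathbf{1}$. Fix $x$ and write $T=T(x)$. Let $T^{(j)}$ be a point of $\mathcal{T}_j$ nearest to $T$, and let $\Delta_j=\norm{T-T^{(j)}}_\infty$. Let $U_j$ be the set of positions of the $\min\{2^j,n\}$ largest coordinates of $T^{(j)}$, with ties broken by a fixed rule. The sets
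\[S_j=S_j(x):=\bigcup_{i<j}U_i\]
form a scheme.

Let $\tau_j=\max_{v\notin U_j}T_v$, with $\tau_j=0$ if $U_j=V$. If $v\notin U_j$, then $T_u\ge T_v-2\Delta_j$ for each of the $2^j$ elements $u\in U_j$. Hence $\tau_j\le T^*_{2^j}+2\Delta_j$, where $T^*$ is the decreasing rearrangement of $T$, padded with zeros. It follows that
\[\sum_{j\ge0}2^j\tau_j\le2\norm{T}_1+2\sum_{j\ge0}2^j\Delta_j\lesssim M.\]

Let $\mathcal{A}_j$ be the set of $\alpha$ contained in $S_j$ but not in $S_{j-1}$. These sets are disjoint, and $\mathcal{A}_1$ is empty because $|S_1|=1<d$. For $j\ge2$, each $\alpha\in\mathcal{A}_j$ contains some $v\notin U_{j-2}$, and then $0<T_v\le\tau_{j-2}$. By \eqref{eq:moment} and the monotonicity of $\psi$,
\[\sum_{j\ge2}\Big\lVert\sum_{\alpha\in\mathcal{A}_j}\xi_\alpha a_\alpha x^\alpha\Big\rVert_{L_{2^j}}\le\sum_{j\ge2}2^j\tau_{j-2}+2\sum_\alpha\sum_{v\in\alpha}\psi(a_\alpha x^\alpha,T_v)\lesssim M.\qedhere\]
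\end{proof}

\subsection{The reverse inequality}
We may realize $\eta_v$ as $1+(g_v^2+\tilde g_v^2)/2$ with independent standard Gaussians $g_v,\tilde g_v$. Then $|g_v|/\sqrt2\le\sqrt{\eta_v}\le1+|g_v|+|\tilde g_v|$. Together with Jensen's inequality, this shows that for every bounded $\mathcal{R}\subseteq[0,\infty)^V$,
\begin{equation}\label{eq:eta-g}
\E\sup_{r\in\mathcal{R}}\sum_v\sqrt{\eta_v}\,r_v\asymp\E\sup_{r\in\mathcal{R}}\sum_v|g_v|r_v.
\end{equation}
In the Rademacher case we also need the theorem of Bednorz and Lata{\l}a.

\begin{theorem}[\cite{BL}]\label{thm:BL}
Every bounded set $\mathcal{Z}\subseteq\R^m$ is contained in a sum $\mathcal{Z}'+\mathcal{Z}''$ with
\[\sup_{z\in\mathcal{Z}'}\norm{z}_1+\E\sup_{z\in\mathcal{Z}''}\langle g,z\rangle\lesssim\E\sup_{z\in\mathcal{Z}}\langle\eps,z\rangle.\]
\end{theorem}

\begin{proof}[Proof of the second inequality in Proposition~\ref{prop:equiv}]
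Let $\mu=\E\norm{A\circ\xi}_{\K}$ and $\mathcal{Z}=\{(a_\alpha x^\alpha)_\alpha:x\in\K\}$. For any tensor $z$, put $r_v(z)=\norm{(z_\alpha)_{\alpha\ni v}}_2$. The map $z\mapsto r(z)$ is $\sqrt d$-Lipschitz for the Euclidean norms of the arrays. For $z\in\mathcal{Z}$ and each mode $\ell$, Khintchine's inequality gives
\[\sum_{v\in V_\ell}r_v(z)\lesssim\E\sum_{v\in V_\ell}\Big|\sum_{\alpha\ni v}\xi_\alpha z_\alpha\Big|\le\mu,\]
where the last step holds because the signs of $(x_v)_{v\in V_\ell}$ can be chosen freely in $\K$.

Decompose each $z\in\mathcal{Z}$ as $z'+z''$, with $\norm{z'}_1\lesssim\mu$ and $\E\sup_z\langle g,z''\rangle\lesssim\mu$. If $\xi=g$ we take $z'=0$, and if $\xi=\eps$ we use Theorem~\ref{thm:BL}. Then
\[\Phi(\eta)\le d\sup_z\norm{z'}_1+\sup_z\sum_v\sqrt{\eta_v}\,r_v(z'')\]
and $\sum_vr_v(z'')\le\sum_vr_v(z)+d\norm{z'}_1\lesssim d\mu$. Centering and symmetrizing the variables $|g_v|$, and then applying the Sudakov--Fernique inequality, we get
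\[\E\sup_z\sum_v|g_v|r_v(z'')\le\sup_z\sum_vr_v(z'')+2\,\E\sup_z\sum_vg_vr_v(z'')\lesssim d\mu+\sqrt d\,\E\sup_z\langle g,z''\rangle\lesssim d\mu.\]
By \eqref{eq:eta-g}, this completes the proof.
\end{proof}

\section{Large entries}\label{sec:large}
In this section the norm is Euclidean, $d\ge3$, and $k=\log(en)$. We consider tensors whose nonzero entries all have the same order of magnitude: for some $b\ge1$,
\begin{equation}\label{eq:scale}
\sigma(A)\le1,\qquad\text{and}\qquad a_\alpha=0\ \text{ or }\ 1/(2b)<a_\alpha^2\le1/b\quad\text{for each }\alpha.
\end{equation}
Each fiber then has at most $2b$ nonzero entries and $\ell_1$ norm at most $\sqrt{2b}$.

\begin{proposition}\label{prop:large}
If $A$ satisfies \eqref{eq:scale} with $1\le b\le k^{1/d}$, then
\[\E\norm{A\circ\eps}\lesssim_d\Big(b\,\big(k\log(ek/b^d)\big)^{d-2}\Big)^{1/(2d-2)}.\]
\end{proposition}

The main case is that of test vectors which are spread out in two modes. Call $\beta=(J,J',v_4,\dots,v_d)$ an \emph{$m$-box} if $J\subseteq V_2$ and $J'\subseteq V_3$ have size at most $m$ and $v_\ell\in V_\ell$. For $i\in V_1$, put
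\[W_i=W_i(\beta):=\sum_{j\in J,\,j'\in J'}a_{i,j,j',v_4,\dots,v_d}^2.\]

\begin{lemma}\label{lem:box}
If $A$ satisfies \eqref{eq:scale} and $m$ is an integer with $b\le m\le2k$, then
\[\E\max_\beta\sum_{i\in V_1}\eta_iW_i(\beta)\lesssim_dkm\log(em/b)+m^2\log(ebm),\]
where the maximum is over all $m$-boxes.
\end{lemma}

The proof describes a set of indices by a small generating set. Similar counts are used to bound clique numbers of random Cayley graphs by Green \cite{Gre} and by Conlon, Fox, Pham, and Yepremyan \cite{CFPY}.

\begin{proof}
Let $\Lambda=\log(ebm)\le3k$ and $Q=4bm^2$.

\emph{A good event.} Given $v_4,\dots,v_d$, call $\{i,j,j'\}$ a \emph{triple} if $a_{i,j,j',v_4,\dots,v_d}\ne0$. Say that $F\subseteq V_1\cup V_2\cup V_3$ is \emph{$f$-generated} if it can be ordered so that each element after the first $f$ forms a triple with two earlier elements. There are at most $n^f(2bQ^2)^s$ such sets of size $s\le Q$. Moreover, $\PP[\eta(F)\ge t]\le4^{|F|}e^{-t/2}$, since $\E e^{\eta_v/2}<4$. As $\log(8bQ^2)\le5\Lambda$, a union bound shows that for a suitable $C_1=C_1(d)$, with probability at least $1/2$,
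\begin{equation}\label{eq:generated}
\eta(F)\le C_1(kf+\Lambda|F|)
\end{equation}
for all $v_4,\dots,v_d$, all $f\ge1$, and all $f$-generated sets $F$ with $|F|\le Q$. The bound is trivial for $f=0$, when $F$ must be empty.

By Lemma~\ref{lem:median}, it suffices to bound $\sum_i\eta_iW_i$ for a fixed $\eta$ satisfying \eqref{eq:generated} and a fixed box. Applying \eqref{eq:generated} to singletons gives $\eta_i\le4C_1k$.

Let $U=J\cup J'$, and call $i\in V_1$ a \emph{color} if $W_i>0$. There are at most $2bm^2$ colors, $W_i\le m$, and $\sum_iW_i\le m^2$. Each color $i$ defines a bipartite graph $G_i$ on $U$, whose edges are the pairs forming a triple with $i$, weighted by the squares of the corresponding entries. Its total weight is $W_i$, each edge has weight at most $1/b$, and each vertex has weighted degree at most $1$.

Order the colors so that $W_i$ is nonincreasing, and mark each color $i$ independently with probability $\eta_i/(4C_1k)$. Let $H_i$ be the graph on $U$ formed by the union of the $G_{i'}$ over marked colors $i'$ preceding $i$. Call an edge of $G_i$ \emph{inner} if its endpoints lie in the same component of $H_i$, and \emph{outer} otherwise. Split $W_i=W_i^{\mathrm{in}}+W_i^{\mathrm{out}}$ accordingly. Below, $\E'$ denotes expectation over the auxiliary random choices only.

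\emph{Outer edges.} For a graph on $U$ in which the component of $u$ has size $s_u$, consider the potential
\[\sum_{u\in U}\log(1+s_u/b)\le2m\log(1+2m/b).\]
Charge the weight of each outer edge of $G_i$ to the endpoint whose component in $H_i$ is smaller, breaking ties arbitrarily. Suppose that $u$ receives total charge $c\in(0,1]$. Then $G_i$ joins $u$ to at least $cb$ vertices outside its component, and to another component of size at least $s_u$. So adding $G_i$ to $H_i$ increases $s_u$ by at least $\max\{s_u,cb\}\ge c(s_u+b)/2$. The term of $u$ in the potential grows by at least $\log(1+c/2)\ge c/3$.

Hence the sum of $W_i^{\mathrm{out}}$ over marked colors is at most $6m\log(1+2m/b)$. Since $W_i^{\mathrm{out}}$ is independent of whether $i$ is marked,
\begin{equation}\label{eq:outer}
\E'\sum_i\eta_iW_i^{\mathrm{out}}\le24C_1km\log(1+2m/b).
\end{equation}

\emph{Inner edges.} Fix $\omega\in(0,m]$, and let
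\[I_\omega=\{i:W_i\ge\omega\},\qquad I_\omega^{\mathrm{in}}=\{i:W_i^{\mathrm{in}}\ge\omega\},\qquad s(\omega)=\max\{\omega,\sqrt{b\omega}\}.\]
Edges of $G_i$ spanning $t$ vertices have total weight at most $\min\{t,t^2/b\}$. So for $i\in I_\omega^{\mathrm{in}}$, the inner edges of $G_i$ span at least $s(\omega)$ vertices. Declare each vertex of $U$ a \emph{root} independently with probability $\min\{1,1/s(\omega)\}$. Say that $i\in I_\omega^{\mathrm{in}}$ is \emph{caught} if some inner edge of $G_i$ contains a root. Given the marks, this has probability at least $1-1/e\ge1/2$.

Let $F$ consist of the roots, the marked colors in $I_\omega$, the vertices of $U$ joined to a root by a path using only these colors, and the caught colors. We claim that $F$ is generated by the roots and the marked colors in $I_\omega$. The vertices of $U$ in $F$ are obtained one at a time along paths. If $i$ is caught, then every color used in $H_i$ is marked and lies in $I_\omega$, by the choice of the order. So both endpoints of some edge of $G_i$ belong to $F$, and they form a triple with $i$. This proves the claim.

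Since $|F|\le2m+|I_\omega|\le Q$, we may apply \eqref{eq:generated} and take expectations:
\[\frac12\E'\eta(I_\omega^{\mathrm{in}})\le\frac14\eta(I_\omega)+\frac{2C_1km}{s(\omega)}+C_1\Lambda(2m+|I_\omega|).\]
Integrate over $\omega\in(0,m]$, using $\int_0^md\omega/s(\omega)=2+\log(m/b)$. This gives
\[\E'\sum_i\eta_iW_i^{\mathrm{in}}\le\frac12\sum_i\eta_iW_i+4C_1km(2+\log(m/b))+6C_1\Lambda m^2.\]
Adding \eqref{eq:outer} and absorbing the first term on the right proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Put
\[\lambda=\log(ek/b^d),\qquad m=\big\lceil(k\lambda/b)^{1/(d-1)}\big\rceil,\qquad D=\big(b(k\lambda)^{d-2}\big)^{1/(d-1)}.\]
Since $1\le\lambda\le k/b^d$, we have $b\le m\le2k$, $\log(em/b)\le2\lambda$, and $D\ge\sqrt k$. By Propositions~\ref{prop:restrictions} and~\ref{prop:equiv} and symmetry between the modes, it suffices to show that
\begin{equation}\label{eq:mode1}
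\E\sup_x\sum_{i\in V_1}N\big((a_\alpha x^\alpha)_{\alpha\ni i},\eta_i\big)\lesssim_d\sqrt D.
\end{equation}
In each mode $\ell\ge2$, split $x$ into a \emph{head}, consisting of its $m$ coordinates of largest absolute value, and a \emph{tail}. A head has $\ell_1$ norm at most $\sqrt m$, and the squared coordinates of a tail are at most $1/m$. As $N$ is subadditive in its first argument, we may treat the $2^{d-1}$ combinations of heads and tails separately.

Suppose first that there is at most one tail. We may assume that modes $3,\dots,d$ are heads. Fixing the indices in these modes leaves a matrix whose rows and columns have $\ell_1$ norm at most $\sqrt{2b}$. By Schur's test, the sum in \eqref{eq:mode1} is at most
\[\sum_\alpha|a_\alpha x^\alpha|\le\sqrt{2b}\,m^{(d-2)/2}\lesssim_d\sqrt D.\]

Otherwise, we may assume that modes $2$ and $3$ are tails. By $N(z,y)\le\sqrt y\norm{z}_2$ and Cauchy--Schwarz in mode $1$, the square of the sum in \eqref{eq:mode1} is at most
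\[\sum_{i\in V_1}\eta_i\sum_{\alpha\ni i}a_\alpha^2\prod_{v\in\alpha\setminus\{i\}}x_v^2.\]
This is linear in $(x_v^2)_{v\in V_\ell}$ for each $\ell\ge2$, so it is maximized at extreme points. In modes $2$ and $3$ these have the form $\mathbf{1}_J/m$ with $|J|\le m$, and in the other modes they are coordinate vectors or zero. The expression is therefore at most $m^{-2}\max_\beta\sum_i\eta_iW_i(\beta)$. By Lemma~\ref{lem:box}, the expectation of this is $O_d(k\lambda/m+\log(ek))=O_d(D)$, and \eqref{eq:mode1} follows.
\end{proof}

\section{Proof of Theorems \ref{thm:main} to \ref{thm:latin}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\K$ is unconditional, $\norm{\cdot}_{\K}$ is a seminorm. By symmetrization,
\begin{equation}\label{eq:sym}
\tfrac12\E\norm{X\circ\eps}_{\K}\le\E\norm{X}_{\K}\le2\,\E\norm{X\circ\eps}_{\K}.
\end{equation}
Condition on $X$, and apply Propositions~\ref{prop:restrictions} and~\ref{prop:equiv} with $A=X$ and $\xi=\eps$.
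\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
The first formula follows from Propositions~\ref{prop:restrictions} and~\ref{prop:equiv} with $\xi=g$, together with \eqref{eq:eta-g}. In the second formula, the lower bound is obtained by taking coordinate vectors in all modes but one.

For the upper bound, consider the contribution of mode $1$ to the first formula. Index the fibers in direction $1$ by $f\in V_2\times\dots\times V_d$. Since every $p_\ell$ is at most $2$, we have $\sum_f(x^f)^2\le1$ on $\K$. By H\"older's inequality and the triangle inequality in $\ell_{q_1/2}$,
\[\sum_{v\in V_1}|g_vx_v|\Big(\sum_fa_{v,f}^2(x^f)^2\Big)^{1/2}\le\Big\lVert\sum_f(x^f)^2\,(a_{v,f}^2g_v^2)_v\Big\rVert_{q_1/2}^{1/2}\le\max_fY_f,\]
where $Y_f=\norm{(a_{v,f}g_v)_v}_{q_1}$. The variables $Y_f'=\norm{(a_{v,f}g_{v,f})_v}_{q_1}$ have the same individual laws and are independent. Hence
\[\PP[\max_fY_f>t]\le\min\Big\{1,\sum_f\PP[Y_f'>t]\Big\}\le2\,\PP[\max_fY_f'>t].\]
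Integrating gives $\E\max_fY_f\le2\,\E\max_fY_f'$. The other modes are treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
The case $d=2$ is Seginer's theorem, so let $d\ge3$ and $k=\log(en)$. By \eqref{eq:sym}, conditioning, and scaling, it suffices to show that $\E\norm{A\circ\eps}\lesssim_dk^{(d-1)/(2d)}$ when $\sigma(A)\le1$.

For each power of two $b\in[1,k^{1/d}]$, let $A^{(b)}$ retain the entries with $1/(2b)<a_\alpha^2\le1/b$. Let $A'$ contain the remaining entries, which have absolute value at most $k^{-1/(2d)}$. By Jensen's inequality, Theorem~\ref{thm:gauss}, and Gaussian concentration for each fiber,
\[\E\norm{A'\circ\eps}\lesssim\E\norm{A'\circ g}\lesssim_d\E\sigma(A'\circ g)\lesssim_d1+k^{-1/(2d)}\sqrt k\lesssim k^{(d-1)/(2d)}.\]
Writing $t=k^{1/d}/b\ge1$, Proposition~\ref{prop:large} gives
\[\E\norm{A^{(b)}\circ\eps}\lesssim_dk^{(d-1)/(2d)}\big(t^{-1}\log^{d-2}(et)\big)^{1/(2d-2)}.\]
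The values of $t$ form a geometric progression, so these bounds sum to $O_d(k^{(d-1)/(2d)})$.

For sharpness we adapt Seginer's example. Let $s=\lfloor(\frac12\log_2n)^{1/d}\rfloor$, and let $A$ be block diagonal with $\lfloor n/(ds)\rfloor\ge\sqrt n$ all-ones blocks of side $s$, padded with zeros. Then $\sigma(A\circ\eps)=\sqrt s$. Each block receives only positive signs with probability $2^{-s^d}\ge n^{-1/2}$, so $\norm{A\circ\eps}\ge s^{d/2}$ with probability at least $1-1/e$. The ratio of the two expectations is therefore at least a constant times $s^{(d-1)/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:latin}]
The upper bound is Proposition~\ref{prop:large} with $d=3$ and $b=1$.

Now let each mode be a copy of $\mathbb{F}_2^r$, let $q=2^r=n/3$ be large, and let $a_{uvw}=1$ exactly when $u+v+w=0$. Then $\sigma(A)=1$. If $x$ lies in the product of the Euclidean balls, Young's convolution inequality with all three exponents equal to $3/2$ gives $\sum_\alpha|a_\alpha x^\alpha|^{4/3}\le1$. For $B=1$ we have $\psi(t,T)\le\min\{|t|,t^2/T\}\le|t|^{4/3}T^{-1/3}$. Taking $k=\log n$ and $T=k^{-3/4}$ in \eqref{eq:moment} shows that the right side of \eqref{eq:weak} is $O(\log^{1/4}n)$.

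For the lower bound we count subspaces, as in \cite{Gre}. Let $s$ be the largest integer with $4^s/s\le\frac12\log q$, and let $m=2^s$, so that $m^2\asymp\log n\cdot\log\log n$. Call an $s$-dimensional subspace $P\subseteq V_1$ \emph{good} if $\eta_v\ge m$ for all nonzero $v\in P$, and let $Y$ be the number of good subspaces.

Let $P,P'$ be independent uniformly random $s$-dimensional subspaces. Any $j$ given linearly independent vectors lie in $P'$ with probability at most $(m/q)^j$, so $\PP[\dim(P\cap P')\ge j]\le(m^2/q)^j$. Since $2^j/j\le m/s$ for $1\le j\le s$,
\[\frac{\E Y^2}{(\E Y)^2}=\E\,e^{(m-1)(|P\cap P'|-1)}\le1+\sum_{j=1}^s\Big(\frac{m^2}{q}\Big)^je^{m2^j}\le1+\sum_{j\ge1}\Big(\frac{m^2}{\sqrt q}\Big)^j=1+o(1).\]
So a good subspace $P$ exists with probability $1-o(1)$. Take $x=m^{-1/2}\mathbf{1}_P$ in each mode. For every nonzero $v\in P\subseteq V_1$, the vector $(a_\alpha x^\alpha)_{\alpha\ni v}$ has $m\le\eta_v$ nonzero coordinates, each equal to $m^{-3/2}$. It therefore contributes $m^{-1/2}$ to the sum in Theorem~\ref{thm:main}, and we conclude that
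\[\E\norm{A\circ\eps}\gtrsim\frac{m-1}{\sqrt m}\gtrsim(\log n\cdot\log\log n)^{1/4}.\qedhere\]
\end{proof}

\end{document}
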